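\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{maintheo}{Theorem}
\renewcommand{\themaintheo}{\Alph{maintheo}}
\newtheorem{mainprop}[maintheo]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rat}{\dashrightarrow}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\BirMori}{BirMori}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Amp}{Amp}

\title{On free quotients of the birational groups of cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

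\begin{document}

\begin{abstract}
We prove that the group of birational selfmaps of any smooth complex cubic hypersurface of dimension at least $4$ surjects onto a free group of continuum rank. So every group of cardinality at most that of $\C$ is a quotient of it. Moreover, it is not generated by its elements of finite order, even together with all maps that preserve a fibration in rational curves or surfaces. The homomorphism counts Sarkisov links centred at elliptic quintics on cubic threefolds over function fields.
\end{abstract}
\maketitle

\section*{Introduction}

A smooth complex cubic hypersurface $X\subset\p^{n+1}$ carries many birational involutions: those attached to its points, and those that preserve the fibres of the projection from a line. For $n=2$, involutions generate the whole group $\Bir(X)$, by the Noether--Castelnuovo theorem. In higher dimension $X$ can be irrational. This is always the case for $n=3$ \cite{CG}, and it is the case for a very general $X$ when $n=4$ \cite{KKPY}. Blanc and Lamy \cite{BL} proposed to look for a trace of this irrationality in the group $\Bir(X)$, by comparing it with the Cremona group $\Bir(\p^n)$.

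Since then, the two groups have been studied through their quotients. Blanc, Lamy and Zimmermann \cite{BLZ} showed that for $n\ge3$ both have infinitely many homomorphisms onto $\Z/2$. Further quotients in dimension $3$, again generated by involutions, are given in \cite{BY,Zik}. For the Cremona group of rank $n\ge4$ much more is true. Lin and Shinder \cite{LS} proved that it surjects onto $\Z$, and Blanc, Schneider and Yasinsky \cite{BSY} that it surjects onto the free group $F_\cc$ of rank $\cc=\lvert\C\rvert$. To our knowledge, no homomorphism onto $\Z$ was known for an irrational cubic. Our main result is the following.

\begin{maintheo}\label{Thm:A}
Let $X\subset\p^{n+1}$ be any smooth complex cubic hypersurface of dimension $n\ge4$. Then there is a surjective homomorphism
$$\Bir(X)\longrightarrow F_\cc .$$
In particular, every group of cardinality at most $\cc$ is a quotient of $\Bir(X)$, and $\Bir(X)$ is not generated by elements of finite order.
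\end{maintheo}

Together with \cite{BSY}, this shows that each of $\Bir(X)$ and $\Bir(\p^n)$ is a quotient of the other. So for $n\ge 4$ the list of quotients of $\Bir(X)$ cannot decide whether $X$ is rational.

We obtain Theorem~\ref{Thm:A} by fibring $X$ in cubic threefolds. A cubic threefold over a field $K$ is \emph{Pfaffian} if its equation is the Pfaffian of a skew-symmetric $6\times6$ matrix of linear forms with coefficients in $K$.

\begin{mainprop}\label{Prop:B}
Let $X\rat S$ be a dominant map of complex varieties with $\dim S\ge1$, and put $K=\C(S)$. Assume that the generic fibre is birational to a smooth Pfaffian cubic threefold $Y$ over $K$ whose intermediate Jacobian is geometrically simple. Then there is a homomorphism $\Bir(X)\to F_\cc$ whose restriction to the subgroup $\Bir_K(Y)$ is surjective.
\end{mainprop}

Every smooth complex cubic threefold is Pfaffian \cite{Bea}, so this applies for instance to the product of a very general one with $\p^1$. The selfmaps of arbitrary genus in \cite{BL} preserve a conic bundle, and other examples there preserve a fibration in cubic surfaces. Maps of these kinds are far from generating our groups.

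\begin{mainprop}\label{Prop:C}
The homomorphisms constructed in Theorem~\ref{Thm:A} and Proposition~\ref{Prop:B} are trivial on every map that permutes the fibres of a rational fibration of $X$ in rational curves or in ruled surfaces.
\end{mainprop}

The link that we use goes back to Fano and Iskovskikh \cite{Isk}, and is the case $(g,d)=(1,5)$ in the list of \cite{BL}. One blows up an elliptic quintic in $Y$, flops, and contracts a divisor to reach a Fano threefold of degree $14$. In the middle of the link lies a singular quartic threefold $Q$. Over a function field we can arrange that the singular points of $Q$ form long Galois orbits. We show that the link then occurs in no relation, except those in which it cancels with its inverse. As its two ends are not isomorphic, the link has a direction, and so it contributes a factor $\Z$ rather than $\Z/2$.

The method does not settle the case of a cubic threefold over $\C$. There the nodes of $Q$ can be blown up one at a time, and this creates relations. We do not know whether the birational group of a general complex cubic threefold is generated by involutions.

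Several ideas come from earlier work. Defining a homomorphism link by link, and excluding relations through the boundedness of Fano varieties, is the strategy of \cite{BLZ}. Links without relations were used by Zikas \cite{Zik}, and links with a direction, between Severi--Brauer surfaces, in \cite{BSY}. Elliptic quintics over non-closed fields appear in \cite{LS}, on a quadric threefold. The Pfaffian description of our link is due to Puts \cite{Put} and Kuznetsov \cite{Kuz}. The study of $Q$ follows Iskovskikh--Manin, Pukhlikov and Corti \cite{IM,Puk,Cor}, and bounding an orbit by Nadel vanishing is a technique of Cheltsov and Shramov \cite{CS}.

Section~\ref{Sec:Link} describes the link and gives a criterion for the rigidity of $Q$. Section~\ref{Sec:Hom} constructs the homomorphism. In Section~\ref{Sec:Proofs} we produce enough links and prove the three statements above.

\section{Elliptic quintics leading to rigid quartics}\label{Sec:Link}

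In this section $K$ is the function field of a complex variety. Its algebraic closure is abstractly isomorphic to $\C$, so results on complex varieties apply over $\overline K$. We write $\p(V)$ for the space of lines in $V$.

\subsection{Preliminaries}\label{Sec:Prelim}
Let $V=K^6$, and let $M(x)$ be a skew form on $V$ that depends linearly on $x\in K^5$. Assume that the cubic threefold
$$Y=\{\Pf M(x)=0\}\subset\p^4$$
is smooth, and let $H$ be its hyperplane class. The Pfaffian hypersurface is singular along the forms of rank at most $2$. So $M(x)$ has rank $4$ at every point of $Y$, and the kernels form a subbundle $N\subset V\otimes\mathcal O_Y$ of rank $2$. Its Pl\"ucker coordinates are the $4\times4$ Pfaffians of $M$, hence $c_1(N^*)=2H$.

A linear form $h\in V^*$ gives a section of $N^*$. Its zero scheme $C_h$ is the locus where $M(x)$ has rank $2$ on $\ker h$, which is a linear section of $\Gr(2,5)$. For general $h$ it is thus a smooth curve of genus $1$ and degree $5$. In particular $c_2(N)\cdot H=5$.

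The second variety attached to $M$ is
$$Y'=\{U\in\Gr(2,V)\mid M(x)|_U=0\text{ for all }x\}.$$

\begin{lemm}
The variety $Y'$ is a smooth Fano threefold of Picard number $1$, index $1$ and degree $14$.
\end{lemm}

\begin{proof}
By adjunction and the Lefschetz theorem, it suffices to see that $Y'$ is a transversal linear section of $\Gr(2,V)$. If this fails at $U\in Y'$, some hyperplane $M(x)$ is tangent to the Grassmannian at $U$, which means that $U=\ker M(x)$. The differential of the Pfaffian at $M(x)$ is proportional to the restriction of forms to $U$. It thus vanishes on every $M(x')$, and $Y$ is singular at $x$: contradiction.
\end{proof}

For $v\in\p(V)$, consider the linear map $x\mapsto M(x)(v,\cdot)$ from $K^5$ to $v^\perp\subset V^*$. These maps form a morphism $\mathcal O(-1)^5\to\Omega(1)$ of bundles of rank $5$ on $\p(V)$. Its determinant is a quartic form, which defines the \emph{Palatini quartic} $W$. Let $\Delta\subset W$ be the locus where the corank is at least $2$, with its reduced structure. If $\mathcal U$ denotes the tautological bundle on $Y'$, we have two surjections
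$$\p(N)\xrightarrow{\ p\ }W\xleftarrow{\ q\ }\p(\mathcal U).$$
Over a point of corank $r$, both fibres are projective spaces of dimension $r-1$. We denote by $\xi$ the hyperplane class of $\p(V)$ and its pull-backs.

\begin{lemm}\label{Lemm:Palatini}
The hypersurface $W$ is reduced and irreducible, and $\Sing W=\Delta$ has pure dimension $1$. The morphisms $p$ and $q$ are isomorphisms over $W\smallsetminus\Delta$. Their fibres over $\Delta$ are lines, and distinct points of $\Delta$ give distinct lines in $Y$.
\end{lemm}

\begin{proof}
A fibre of $p$ is a linear subspace of $Y$, hence a point or a line. If one line served two points of $\Delta$, then $N$ would be trivial on it, whereas it has degree $-2$. On $\p(N)$, writing $c_i=c_i(N^*)$, we have
$$\xi^4=c_1^3-2c_1c_2=4,\qquad H\cdot\xi^3=H\cdot(c_1^2-c_2)=7.$$
So $p$ is birational onto a hypersurface of degree $4$, and $W$ is reduced and irreducible. Over $W\smallsetminus\Delta$ the corank is constant, and the kernel and cokernel give inverses of $p$ and $q$. Along $\Delta$ the determinant vanishes to order at least $2$. Hence $\Sing W=\Delta$.

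Suppose that $p$ contracts a prime divisor, of class $aH+b\xi$. Then $7a+4b=0$, so its degree $b$ over $Y$ is a positive multiple of $7$. This gives at least seven lines through a general point of $Y$, but there are only six. Hence $\dim\Delta\le1$. The set $\Delta$ is not empty, because $W$ has Picard number $1$ and $\p(N)$ has Picard number $2$. Being a locus of corank $2$, it has codimension at most $4$ in $\p(V)$ at each point.
\end{proof}

\subsection{The curve $\Delta$ has no component of small degree}

\begin{lemm}\label{Lemm:degree}
Assume that the intermediate Jacobian $J$ of $Y_{\overline K}$ is simple. Then every irreducible component of $\Delta_{\overline K}$ has geometric genus at least $5$ and degree at least $10$.
\end{lemm}

\begin{proof}
Let $\Gamma$ be the normalisation of a component, of degree $k$. By Lemma~\ref{Lemm:Palatini}, it has a non-constant map to the surface of lines of $Y$. This surface is immersed in $J$ by the Abel--Jacobi map \cite{CG}. As $J$ is simple of dimension $5$, the genus of $\Gamma$ is at least $5$.

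Let $\Lambda\to\Gamma$ be the $\p^1$-bundle formed by the fibres of $p$. On $\Lambda$ the bundle $N$ contains $\mathcal O(-\xi)$ as a subbundle, and $\xi^2=0$, $H\cdot\xi=k$. Therefore
$$c_2(N)\cdot\Lambda=\xi\cdot(2H-\xi)\cdot\Lambda=2k.$$
Since $c_2(N)\equiv\frac53H^2$ on $Y$, we get $6k=5\,H^2\cdot\Lambda$, so $5$ divides $k$.

A curve of degree $5$ and genus greater than $2$ lies in a plane, by Castelnuovo's bound. But $\Delta$ is cut out by cubics, namely the partial derivatives of the equation of $W$. If it contained a plane quintic, it would contain the plane. Hence $k\ge10$.
\end{proof}

\subsection{Quartics without singular points of small degree}
Let $Q\subset\p^4_K$ be a quartic threefold with terminal singularities. We say that $Q$ is \emph{rigid} if the pair $(Q,\frac1m\M)$ is canonical for every $m\ge1$ and every linear system $\M\subset\lvert-mK_Q\rvert$ that is defined over $K$ and has no fixed component. We do not assume that $Q$ is $\Q$-factorial.

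\begin{prop}\label{Prop:rigid}
If every closed point of $\Sing Q$ has degree at least $10$ over $K$, then $Q$ is rigid.
\end{prop}

\begin{proof}
Take $\M$ as above, and work over $\overline K$. For general members $M_1,M_2$, the cycle $M_1\cdot M_2$ has degree $4m^2$. Call an irreducible curve \emph{heavy} if its coefficient in this cycle is greater than $m^2$. The union of the heavy curves is Galois invariant, of degree at most $3$. The finite set $\Sing Q$ is cut out by cubics, so this union contains at most $9$ singular points. By the hypothesis, it contains none.

We now exclude each possible centre of non-canonical singularities.

\emph{Curves.} If the centre is a curve $\Gamma$, of degree $\delta$, then $\M$ has multiplicity $\mu>m$ along $\Gamma$. So $\Gamma$ is heavy and lies in the smooth locus of $Q$. We use Pukhlikov's cone. Take a general point $z\in\p^4$, and the ruled surface over the normalisation of $\Gamma$ formed by the lines joining $z$ to $\Gamma$. On this surface $Q$ cuts the section given by $\Gamma$ and a residual curve $\Gamma'$ of degree $3\delta$. They meet at the zeros of the polar cubic of $z$. The polar cubics have no base-point on $\Gamma$, so these are $3\delta$ distinct points. By a dimension count, only finitely many pairs of distinct points in $\Gamma\times M_1$ are collinear with $z$, so no component of $\Gamma'$ maps into $M_1$. We get $3\delta m=M_1\cdot\Gamma'\ge3\delta\mu$, a contradiction.

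\emph{Smooth points.} If the centre is a smooth point, then $M_1\cdot M_2$ has multiplicity greater than $4m^2$ there \cite[Corollary~3.4]{Cor}. This exceeds its degree.

\emph{Singular points.} Let $\nu$ be a divisorial valuation centred at a singular point $x$, with discrepancy $a$, such that $\nu(\M)>ma$. As $Q$ is terminal and Gorenstein, we have $a\ge1$, so $\frac2m\nu(\M)>a+1$. For a rational $c<2$ close to $2$, the pair $(Q,\frac cm\M)$ is therefore not klt at $x$, nor at its conjugates. Let $\Xi\subset Q$ be the subscheme defined by its multiplier ideal $\mathcal J$.

The scheme $\Xi$ contains no surface. A curve in $\Xi$ has coefficient at least $4m^2/c^2>m^2$ in $M_1\cdot M_2$, by \cite[Theorem~3.1]{Cor} applied on a general hyperplane section. It is thus heavy, and avoids $\Sing Q$. So $x$ and its conjugates are at least $10$ isolated points of $\Xi$. On the other hand, $\mathcal O_Q(1)-(K_Q+\frac cm\M)$ is ample, so $H^1(Q,\mathcal J(1))=0$ by Nadel vanishing. This gives $h^0(\mathcal O_\Xi(1))\le h^0(\mathcal O_Q(1))=5$, a contradiction.
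\end{proof}

\subsection{Summary: the link associated with a hyperplane}\label{Sec:Summary}
We say that $h\in V^*$ is \emph{transversal} if the following open conditions hold: the hyperplane $\{h=0\}$ meets $\Delta$ transversally at smooth points, and the zero schemes $C_h\subset Y$ and $C'_h\subset Y'$ of $h$, as a section of $N^*$ and of $\mathcal U^*$, are smooth curves. Both curves are then geometrically connected, being linear sections of $\Gr(2,5)$.

For such an $h$, put $Q_h=W\cap\{h=0\}$. Then $Z=p^{-1}(Q_h)$ is the blow-up of $Y$ along $C_h$, and $Z'=q^{-1}(Q_h)$ is the blow-up of $Y'$ along $C'_h$. By Lemma~\ref{Lemm:Palatini}, both are small resolutions of $Q_h$. So $Q_h$ is a terminal quartic with $\Sing Q_h=\Delta\cap\{h=0\}$, and we obtain a birational map $\chi_h$:
$$\xymatrix@R=14pt{
Z\ar[d]\ar[r]&Q_h&Z'\ar[l]\ar[d]\\
Y\ar@{-->}[rr]^{\chi_h}&&Y'.}$$
Let $E$ and $E'$ be the two exceptional divisors. They are distinct as divisors of $Q_h$, since otherwise the Fano threefolds $Y$ and $Y'$ would be isomorphic in codimension $1$, hence isomorphic. The map $\chi_h$ determines $C_h$, which is the centre of the only divisor that it extracts. It thus determines $Q_h$, the anticanonical model of $Z$.

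\begin{lemm}\label{Lemm:contractions}
Let $Q_h\rat P$ be a birational contraction to a normal projective threefold over $K$. Then $P$ has no morphism onto a curve or a surface. If $P$ is Fano with class group of rank $1$, then one of the induced maps $Y\rat P$, $Y'\rat P$ is an isomorphism.
\end{lemm}

\begin{proof}
The group $\Cl(Z)=\Cl(Q_h)$ has rank $2$, and no multiple of $E$ or of $E'$ moves. So $E$ and $E'$ span the pseudo-effective cone, and every effective divisor that is not big is a multiple of one of them. This gives the first assertion. In the second case exactly one divisor is contracted, and it is $E$ or $E'$. Then $P$ is isomorphic in codimension $1$ to $Y$ or $Y'$, and such a map between Fano varieties is an isomorphism.
\end{proof}

\section{A homomorphism to a free group}\label{Sec:Hom}

In this section all Mori fibre spaces are complex, projective, $\Q$-factorial and terminal, of a fixed dimension $n\ge4$.

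\subsection{Sarkisov links and their relations}
Following \cite[\S3]{BLZ}, a \emph{rank $r$ fibration} is a fibration $T/B$ with $\dim B<\dim T$ and $\rho(T/B)=r$, such that $T$ is a Mori dream space over $B$, the divisor $-K_T$ is big over $B$, the base carries a klt boundary, and every MMP from $T$ over $B$ stays $\Q$-factorial and terminal. It \emph{dominates} $T'/B'$ if it factors as $T\rat T'\to B'\to B$, where $T\rat T'$ is a birational contraction and $B'\to B$ has connected fibres. Two facts from the same source will be used. First, $T'/B$ is then also a rank $r'$ fibration, for some $r'$. Second, after a sequence of log-flips over $B$, the divisor $-K_T$ becomes relatively nef, with small anticanonical morphism.

Rank $1$ fibrations are Mori fibre spaces, and rank $2$ fibrations correspond to Sarkisov links. A link $X_1\rat X_2$ that both extracts and contracts a divisor is of type II. In that case $X_1$, $X_2$ and the rank $2$ fibration $R/B$ have the same base, and $R\to X_1$ is the extraction of that divisor. The links dominated by a rank $3$ fibration form a cycle, called an \emph{elementary relation}.

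\begin{theo}[{\cite{HM,Kal}, \cite[Theorem~4.28]{BLZ}}]\label{Thm:presentation}
The groupoid $\BirMori(X)$ of birational maps between Mori fibre spaces birational to $X$ is generated by Sarkisov links and isomorphisms. All relations follow from the elementary relations and from the trivial ones, which concern inverses and composition with isomorphisms.
\end{theo}

We shall also need the way in which factorisations are obtained. For a smooth projective uniruled variety $\hat X$, let $\partial\subset N^1(\hat X)_{\mathbb R}$ be the set of classes in $K_{\hat X}+\Amp(\hat X)$ that are pseudo-effective and not big.

\begin{theo}[{\cite{BCHM}, \cite[\S3]{HM}, \cite[\S4]{BLZ}}]\label{Thm:geography}
The hypersurface $\partial$ has a locally finite decomposition into polyhedral cells with the following properties.
\begin{enumerate}
\item To each open cell is attached a Mori fibre space $X/B$, with a birational contraction $\hat X\rat X$. The variety $X$ is the ample model of the big classes near the cell. For a class $D$ in the cell, $B$ is the ample model of $D$, and the image of $D$ on $X$ is a pull-back from $B$.
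\item If two open cells are adjacent along a cell of codimension $1$, the induced map between their Mori fibre spaces is a Sarkisov link or an isomorphism.
\end{enumerate}
\end{theo}

Suppose that $\sigma\colon\hat X\to X$ is a birational morphism onto a Mori fibre space $\pi\colon X\to B$, with exceptional divisors $G_i$. Choose an effective exceptional divisor $F$ such that $-F$ is $\sigma$-ample. For $A_B$ sufficiently ample on $B$ and $0<\eps\ll1$, the class
\begin{equation}\label{eq:start}
K_{\hat X}+\bigl(\sigma^*(-K_X+\pi^*A_B)-\eps F\bigr)=\sigma^*\pi^*A_B+\sum c_iG_i
\end{equation}
belongs to $\partial$, and all $c_i$ are positive. The big classes near it have ample model $X$, so the open cells around it have $X/B$ attached to them.

\subsection{Relations over a smaller base}
Let $K=\C(B)$ with $\dim B\ge1$, and let $C$ be a curve over $K$. We view $C$ as the generic fibre of a dominant map $\mathcal C\rat B$ of complex varieties. We denote by $\gamma(C)$ the least geometric genus of a covering family of curves on $\mathcal C$ that are not contracted in $B$. This is a relative version of the covering genus used in \cite{BLZ}.

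\begin{lemm}\label{Lemm:bounded}
There is an integer $g(n)$ with the following property. Let $R/B$ be a rank $2$ fibration and $R\to X_1$ a divisorial contraction over $B$, which on the generic fibres is the blow-up of a smooth geometrically connected curve $C$ in a smooth threefold. If $R/B$ is dominated by a rank $3$ fibration $T/B'$ with $\dim B'<\dim B$, then $\gamma(C)\le g(n)$.
\end{lemm}

\begin{proof}
Make $-K_T$ and $-K_{X_1}$ nef over $B'$ by log-flips. Let $T_b$ and $X_b$ be the resulting fibres over a general point $b\in B'$. They are terminal weak Fano varieties of some dimension $d\le n$, and $T_b\rat X_b$ is a birational contraction. By Birkar's theorem (\cite{Bir}, see \cite[\S5]{BLZ}) there are integers $m$ and $c$, depending only on $n$, such that on any such variety $-mK$ is Cartier and base-point-free, defines the anticanonical morphism, and $(-K)^d\le c$.

Let $\mathcal E$ be the exceptional divisor of $R\to X_1$, and let $G\subset T_b$ be the fibre over $b$ of its transform. On a common resolution, denote by $D$ and $D'$ the pull-backs of $-K_{T_b}$ and $-K_{X_b}$. Both are nef, and $D'-D$ is effective by the negativity lemma. The coefficient of $G$ in $D'-D$ is its discrepancy over $X_b$, which is at least $1/m$. Hence
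$$c\ge (D')^d\ge D'\cdot D^{d-1}\ge\tfrac1m\,G\cdot D^{d-1}.$$
The anticanonical morphism of $T_b$ is small, so $\lvert mD\rvert$ maps $G$ birationally onto a variety of degree at most $m^dc$. Its general linear curve sections have bounded genus and join two general points. They are not contracted in $B$, since $G$ dominates the fibre of $B\to B'$ over $b$, which has positive dimension. As $b$ varies these curves cover $\mathcal E$, and their images cover $\mathcal C$.
\end{proof}

\subsection{Special links}
Consider a Sarkisov link from $X_1/B_1$ to $X_2/B_2$. We call it \emph{special} if
\begin{itemize}
\item it identifies $\C(B_1)$ and $\C(B_2)$ with one field $K$;
\item on the generic fibres it is, up to isomorphisms, a map $\chi_h\colon Y\rat Y'$ as in \S\ref{Sec:Summary};
\item the quartic $Q_h$ is rigid, and $\gamma(C_h)>g(n)$.
\end{itemize}
The inverse of a special link is not special, because $Y'$ is not a cubic threefold. The \emph{label} of the link, or of $\chi_h$, is the finite list of the residue fields of the singular points of $Q_h$, each taken up to isomorphism over $\C$. Let $\mathbf F$ be the free group with one generator $e_\lambda$ for each label $\lambda$.

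\begin{prop}\label{Prop:hom}
There is a homomorphism $\varphi\colon\BirMori(X)\to\mathbf F$ that sends each special link of label $\lambda$ to $e_\lambda$, its inverse to $e_\lambda^{-1}$, and all other links and isomorphisms to $1$.
\end{prop}

\begin{proof}
The trivial relations are respected. By Theorem~\ref{Thm:presentation}, it remains to consider the elementary relation of a rank $3$ fibration $T/B'$ that dominates a special link. This link is of type II. Let $R/B$ be its rank $2$ fibration, and put $K=\C(B)$ and $Q=Q_h$. The generic fibre $R_K$ is isomorphic to $Q$ in codimension $1$. By Lemma~\ref{Lemm:bounded}, the morphism $B\to B'$ is birational. So we get a birational contraction $T_K\rat Q$.

We claim that it contracts no divisor. Suppose that it contracts $G$. The threefold $T_K$ is isomorphic in codimension $1$ to its anticanonical model, on which $\mathcal O(-mK-G)$ is globally generated for $m$ large and divisible. So $\M_T=\lvert-mK_{T_K}-G\rvert$ has no fixed component. Its image on $Q$ is a system $\M\subset\lvert-mK_Q\rvert$, defined over $K$ and without fixed component. Since $Q$ is rigid, $K_{T_K}+\frac1m\M_T$ is $\Q$-linearly equivalent to an effective combination of the contracted divisors. But it is also equivalent to $-\frac1mG$, which is absurd.

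Now let $X_i/B_i$ be any Mori fibre space in the relation. By the claim, its generic fibre over $B'$ is a birational contraction of $Q$. By Lemma~\ref{Lemm:contractions}, the morphism $B_i\to B'$ is birational, and this generic fibre is $Y$ or $Y'$, compatibly with the identification of function fields. Each link of the relation therefore induces on the generic fibres the identity, $\chi_h$ or $\chi_h^{-1}$, and is sent to $1$, $e_\lambda$ or $e_\lambda^{-1}$ accordingly. Around the cycle $\chi_h$ and $\chi_h^{-1}$ alternate, so the product is $1$.
\end{proof}

\subsection{The image of $\chi_h$}
Between arbitrary models of $Y$ and $Y'$, the map $\chi_h$ need not be a single link. We check that the additional links do not contribute.

\begin{prop}\label{Prop:value}
Let $S$ be a smooth projective variety of dimension $n-3$, and let $\chi_h\colon Y\rat Y'$ be defined over $K=\C(S)$, with label $\lambda$. Assume that $Q=Q_h$ is rigid and that $\gamma(C_h)>g(n)$. Let $X/B$ and $X'/B'$ be Mori fibre spaces with generic fibres $Y$ and $Y'$, where $B\to S$ and $B'\to S$ are birational morphisms. Then the map $X\rat X'$ given by $\chi_h$ is sent by $\varphi$ to $e_\lambda$.
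\end{prop}

\begin{proof}
Let $\mathcal Q\subset S\times\p^5$ be the closure of $Q$. We resolve its singularities, and its maps to $X$ and $X'$, by blowing up centres disjoint from the smooth locus of $Q$. This gives a smooth variety $\hat X$ with morphisms to $\mathcal Q$, $X$ and $X'$. It carries an effective divisor $F$ such that $-F$ is ample over $\mathcal Q$, and such that the horizontal components of $F$ are exceptional over $Q$. Here \emph{horizontal} and \emph{vertical} refer to $S$. Let $A$ be the pull-back of an ample divisor on $S$.

For $P\in\{Y,Y',Q\}$, let $\Phi_P$ be the set of classes in $K_{\hat X}+\Amp(\hat X)$ that can be written
$$aA+D_v+\sum c_iG_i,\qquad a>0,\quad c_i>0,$$
where $D_v$ is effective and vertical, and the $G_i$ are all the horizontal divisors that are exceptional over $P$. This is a convex subset of $\partial$. Any vertical prime divisor is contained in a vertical member of some $\lvert kA\rvert$. So $\Phi_P$ is open in the subspace spanned by the vertical divisors and the $G_i$. The codimension of this subspace is the rank of $\Cl(P)$. In particular $\Phi_Y$ and $\Phi_{Y'}$ are open in $\partial$. They contain the classes \eqref{eq:start} associated with $X/B$ and $X'/B'$ respectively.

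\emph{Cells that meet $\Phi_Y$.} Let $X_1/B_1$ be attached to an open cell that contains a rational class $D\in\Phi_Y$. The restriction of $D$ to the generic fibre is exceptional over $Y$, and $D\ge aA$. So the ample model $B_1$ has function field $K$. The image of $D$ is trivial on the generic fibre $(X_1)_K$, so all the $G_i$ are contracted in $X_1$. Thus $Y\rat(X_1)_K$ is a birational contraction of Fano varieties. It is an isomorphism, since $Y$ has Picard number $1$. The same holds for $Y'$.

\emph{The wall $\Phi_Q$.} For $0<\eps\ll1$ and $k\gg0$, the class $\xi+kA-\eps F$ is ample. Since $Q$ is terminal with $-K_Q=\xi$, adding $K_{\hat X}$ to it gives an element of $\Phi_Q$. So $\Phi_Q$ is not empty. A class near a point of $\Phi_Q$ can be written uniquely as $D+sE+tE'$ with $D\in\Phi_Q$, where $E$ and $E'$ now denote the corresponding divisors of $\hat X$. By the proof of Lemma~\ref{Lemm:contractions}, this class is pseudo-effective if and only if $s,t\ge0$. So locally $\Phi_Q$ separates $\partial$ into the part $s>0=t$, which lies in $\Phi_Y$, and the part $t>0=s$, which lies in $\Phi_{Y'}$.

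We now join the classes associated with $X/B$ and $X'/B'$ by a general path that runs in $\Phi_Y$, crosses $\Phi_Q$ once, and continues in $\Phi_{Y'}$. By Theorem~\ref{Thm:geography}, it factorises $X\rat X'$ into links. One of them induces $\chi_h$ on the generic fibres, and is special. All the others induce isomorphisms.
\end{proof}

\section{Existence of special links and proof of Theorem~\ref{Thm:A}}\label{Sec:Proofs}

\subsection{Choice of the hyperplanes}
We take the setting of Proposition~\ref{Prop:B}, with $S$ smooth and projective and $n=\dim X$. We fix a Pfaffian representation of $Y$ and a very ample divisor $A$ on $S$. Up to a scalar in $K$, an element of
$$\mathcal H_d=(\C^6)^*\otimes H^0(S,dA)$$
defines a linear form $h\in V^*$. For each $K$-irreducible component $\Delta_i$ of $\Delta$, let $\mathcal D_i$ be a resolution of its closure in $S\times\p^5$.

\begin{lemm}\label{Lemm:general}
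For $d\gg0$ and general $h\in\mathcal H_d$, the form $h$ is transversal, the quartic $Q_h$ is rigid, and $\gamma(C_h)>g(n)$. The label of $\chi_h$ consists of the function fields of the divisors $\{h=0\}\subset\mathcal D_i$, which are smooth and irreducible.
\end{lemm}

\begin{proof}
The value of $h$ at a given general point of $S$ is arbitrary. So a general $h$ avoids any given proper closed subset of $\p(V^*)$, and is transversal.

The variety $\mathcal D_i$ has dimension $\dim S+1\ge2$, and $\mathcal H_d$ gives on it a base-point-free system that defines a birational morphism. By Bertini's theorem, the divisor $\{h=0\}\subset\mathcal D_i$ is smooth and irreducible. Its generic fibre $\Delta_i\cap\{h=0\}$ is thus a single closed point. By Lemma~\ref{Lemm:degree} this point has degree at least $10$, so $Q_h$ is rigid by Proposition~\ref{Prop:rigid}.

Finally, choose a smooth projective model $\pi\colon\mathcal Y\to S$ of $Y$ on which the map $Y\to\Gr(2,6)$ extends to a morphism. This extends $N$ to $\mathcal Y$. The divisor $K_{\mathcal Y}+c_1(N^*)$ is trivial on $Y$, so it is equivalent to $D_v-d_0\pi^*A$ for an effective vertical $D_v$ and an integer $d_0$. The sections in $\mathcal H_d$ generate $N^*\otimes\pi^*\mathcal O(dA)$. So the zero scheme of a general one is smooth of codimension $2$. Its component $\mathcal C$ with generic fibre $C_h$ satisfies
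$$K_{\mathcal C}\sim\bigl(D_v+(2d-d_0)\pi^*A\bigr)|_{\mathcal C}.$$
A general curve $\Gamma$ in a covering family of $\mathcal C$, of geometric genus $g$, satisfies $2g-2\ge K_{\mathcal C}\cdot\Gamma$. If it is not contracted by $\pi$, then $2g-2\ge 2d-d_0$ for $d$ large. Hence $\gamma(C_h)>g(n)$ for $d\gg0$.
\end{proof}

\begin{lemm}\label{Lemm:labels}
For $d$ even and large, the maps $\chi_h$ given by Lemma~\ref{Lemm:general} have $\cc$ distinct labels.
\end{lemm}

\begin{proof}
Choose general $f_1,f_2\in H^0(S,\frac d2A)$. Their zero sets are smooth of general type, or finite if $S$ is a curve. The components of a general fibre of $\mathcal D_1\to S$ have positive genus by Lemma~\ref{Lemm:degree}. So each divisor $\{f_j=0\}\subset\mathcal D_1$ has a component that is not uniruled.

Take general $h_0\in(\C^6)^*$ and $h_1\in\mathcal H_d$. Let $\mathcal T\to\A^1$ be the family of divisors on $\mathcal D_1$ defined by $f_1f_2h_0+th_1$, for $t\in\A^1$. Lemma~\ref{Lemm:general} applies for all but finitely many $t$. Since a label is a finite list, it suffices to show that each birational class contains only countably many fibres $\mathcal T_t$.

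Suppose that uncountably many are birational to one smooth projective variety $P$. The Hilbert scheme of graphs has countably many components. So there are a smooth curve $\Gamma$, finite over $\A^1$, and a birational map $\mathcal T\times_{\A^1}\Gamma\rat P\times\Gamma$ over $\Gamma$. Let $o\in\Gamma$ lie over $0$. The two non-uniruled components of $\mathcal T_0$ give two distinct non-uniruled divisors over $P\times\Gamma$, centred in $P\times\{o\}$. At most one is $P\times\{o\}$ itself. The other is exceptional over a smooth variety, hence ruled by Abhyankar's lemma \cite[VI.1.2]{Kol}: contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:B}]
By the MMP over $S$, the threefolds $Y$ and $Y'$ have models that are Mori fibre spaces as in Proposition~\ref{Prop:value}. We replace $X$ by the first one. By Lemma~\ref{Lemm:labels}, we can choose forms $h_i$, indexed by a set $I$ of cardinality $\cc$, such that the maps $\chi_{h_i}$ satisfy the hypotheses of Proposition~\ref{Prop:value} and have distinct labels $\lambda_i$. Fix $j\in I$. Then $\chi_{h_j}^{-1}\circ\chi_{h_i}$ belongs to $\Bir_K(Y)$, and
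$$\varphi(\chi_{h_j}^{-1}\circ\chi_{h_i})=e_{\lambda_j}^{-1}e_{\lambda_i}.$$
We compose $\varphi$ with the projection of $\mathbf F$ onto the free group on the $e_{\lambda_i}$ with $i\ne j$. Every generator is then the image of an element of $\Bir_K(Y)$.
\end{proof}

\subsection{Cubic hypersurfaces: the proof of Theorem~\ref{Thm:A}}
A line $\ell$ on a smooth cubic threefold $\{f=0\}$ is \emph{of the first type} if the partial derivatives of $f$ span all quadratic forms on $\ell$. The other lines form a family of dimension $1$ \cite{CG}.

\begin{lemm}\label{Lemm:Pfaffian}
Let $Y=\{f=0\}\subset\p^4_K$ be a smooth cubic threefold. Assume that $\Sigma=Y\cap\{x_4=0\}$ is a smooth surface defined over $\C$, and contains a line $\ell$ of the first type in $Y$. Then $Y$ is Pfaffian.
\end{lemm}

\begin{proof}
View $\Sigma$ as the blow-up of six points in $\p^2$, with $\ell$ the transform of the conic through five of them. A general line of $\p^2$ gives a twisted cubic $\Gamma\subset\Sigma$ that meets $\ell$ in a general pair of points. Choose complex coordinates such that $\ell=\{x_1=x_2=x_4=0\}$ and such that $\Gamma$ is defined in $\{x_4=0\}$ by
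$$q_1=x_0x_2-x_1^2,\qquad q_2=x_1x_3-x_2^2,\qquad q_3=x_0x_3-x_1x_2.$$

The restrictions of $\partial_1f,\partial_2f,\partial_4f$ are a basis of the quadratic forms on $\ell$. The first two span a pencil that depends only on $\Sigma$, so it does not contain the equation $x_0x_3$ of $\Gamma\cap\ell$. After a substitution $x_1\mapsto x_1+\alpha x_4$, $x_2\mapsto x_2+\beta x_4$ with $\alpha,\beta\in K$, we can thus assume that $\partial_4f|_\ell=c\,x_0x_3$ with $c\in K^*$.

Write $f=l_1q_1+l_2q_2+l_3q_3+x_4r$, with $l_i$ linear in $x_0,\dots,x_3$. Since $\ell\subset\Sigma$, the form $l_3$ is a combination of $x_1$ and $x_2$. By the identities
$$x_1q_3=x_2q_1+x_0q_2,\qquad x_2q_3=x_3q_1+x_1q_2,$$
we can take $l_3=0$. As $r|_\ell=c\,x_0x_3$, there is a linear form $u$ such that $r\equiv c(q_3-x_4u)$ modulo $(x_1,x_2)$. So $f$ is a combination, with linear coefficients, of the five quadrics
$$q_1,\quad q_2,\quad q_3-x_4u,\quad x_1x_4,\quad x_2x_4.$$
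Up to sign, these are the $4\times4$ Pfaffians of
$$\begin{pmatrix}
0&u&x_0&x_1&x_2\\
-u&0&x_1&x_2&x_3\\
-x_0&-x_1&0&0&x_4\\
-x_1&-x_2&0&0&0\\
-x_2&-x_3&-x_4&0&0
\end{pmatrix}.$$
Adding the five coefficients, with suitable signs, as a sixth row and column gives a skew matrix with Pfaffian $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:A}]
Choose a general flag $\p^3\subset\p^4\subset\p^5$ in $\p^{n+1}$, and let $X\rat S=\p^{n-3}$ be the projection from $\p^3$. Its generic fibre is a smooth cubic threefold $Y$ over $K=\C(S)$, with the smooth complex surface $\Sigma=X\cap\p^3$ as a hyperplane section.

The surface $\Sigma$ is a general hyperplane section of the fibre $X\cap\p^4$. By a dimension count, all its lines are of the first type in this fibre, hence also in $Y$. So $Y$ is Pfaffian by Lemma~\ref{Lemm:Pfaffian}.

The fibres contained in $\p^5$ form a Lefschetz pencil on a smooth cubic fourfold. The monodromy group of this pencil is Zariski dense in the symplectic group of $H^3$ \cite[Th\'eor\`eme~4.4.1]{Del}. So no subgroup of finite index preserves a proper non-zero subspace, and the intermediate Jacobian of $Y_{\overline K}$ is simple. Proposition~\ref{Prop:B} now gives the surjection. The other assertions hold because $F_\cc$ is torsion-free and surjects onto every group of cardinality at most $\cc$.
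\end{proof}

\subsection{Maps that preserve a fibration}

\begin{proof}[Proof of Proposition~\ref{Prop:C}]
Let $f\in\Bir(X)$ permute the fibres of a rational fibration $X\rat S'$, where $S'$ is projective of dimension at least $n-2$ and the general fibre is uniruled. We show that $\varphi(f)=1$. This property is invariant under conjugation in $\BirMori(X)$. By the MMP over $S'$, we can thus assume that $X/B$ is a Mori fibre space with a morphism $B\to S'$.

Let $\sigma_0,\sigma_1\colon\hat X\to X$ be a smooth resolution of $f$, so that $\sigma_1=f\circ\sigma_0$. Let $A_0$ and $A_1$ be the two pull-backs of a very ample divisor on $S'$. For $s\in[0,1]$ put
$$D_s=K_{\hat X}+(4n+2)\bigl((1-s)A_0+sA_1\bigr).$$
Both $A_j$ are trivial on the general fibre, so $D_s$ is not pseudo-effective. Let $\Psi\subset\partial$ be the open set of classes of the form $D_s+L$ with $L$ ample. For each $s$, each ample ray contains exactly one $L$ with $D_s+L\in\partial$, and it depends continuously on these data. So $\Psi$ is connected. For $A_B$ sufficiently ample, it contains the classes \eqref{eq:start} associated with $\sigma_0$ and $\sigma_1$.

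Every class in $\Psi$ has the form $K_{\hat X}+L'+(2n+1)A_j$, with $L'$ ample and $j\in\{0,1\}$. Extremal rays have length at most $2n$, so the MMP of such a class takes place over $S'$, and its ample model maps onto $S'$. By Theorem~\ref{Thm:geography}, a general path in $\Psi$ thus factorises $f$ into links between Mori fibre spaces whose bases have dimension at least $n-2$. Special links have a base of dimension $n-3$, so $\varphi(f)=1$.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[Bea]{Bea} A.~Beauville, \emph{Determinantal hypersurfaces}, Michigan Math. J. \textbf{48} (2000).

\bibitem[Bir]{Bir} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

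\bibitem[BL]{BL} J.~Blanc and S.~Lamy, \emph{On birational maps from cubic threefolds}, North-West. Eur. J. Math. \textbf{1} (2015).

\bibitem[BLZ]{BLZ} J.~Blanc, S.~Lamy and S.~Zimmermann, \emph{Quotients of higher-dimensional Cremona groups}, Acta Math. \textbf{226} (2021).

\bibitem[BSY]{BSY} J.~Blanc, J.~Schneider and E.~Yasinsky, \emph{Birational maps of Severi--Brauer surfaces, with applications to Cremona groups of higher rank}, arXiv:2211.17123.

\bibitem[BY]{BY} J.~Blanc and E.~Yasinsky, \emph{Quotients of groups of birational transformations of cubic del Pezzo fibrations}, J. \'Ec. polytech. Math. \textbf{7} (2020).

\bibitem[CS]{CS} I.~Cheltsov and C.~Shramov, \emph{Cremona groups and the icosahedron}, CRC Press, 2016.

\bibitem[CG]{CG} C.~H. Clemens and P.~Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. \textbf{95} (1972).

\bibitem[Cor]{Cor} A.~Corti, \emph{Singularities of linear systems and $3$-fold birational geometry}, in: Explicit birational geometry of $3$-folds, Cambridge Univ. Press, 2000.

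\bibitem[Del]{Del} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[HM]{HM} C.~Hacon and J.~McKernan, \emph{The Sarkisov program}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[Isk]{Isk} V.~A. Iskovskikh, \emph{Birational automorphisms of three-dimensional algebraic varieties}, J. Soviet Math. \textbf{13} (1980).

\bibitem[IM]{IM} V.~A. Iskovskikh and Yu.~I. Manin, \emph{Three-dimensional quartics and counterexamples to the L\"uroth problem}, Mat. Sb. \textbf{86} (1971).

\bibitem[Kal]{Kal} A.-S. Kaloghiros, \emph{Relations in the Sarkisov program}, Compos. Math. \textbf{149} (2013).

\bibitem[KKPY]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev and T.~Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

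\bibitem[Kuz]{Kuz} A.~Kuznetsov, \emph{Derived categories of cubic and $V_{14}$ threefolds}, Proc. Steklov Inst. Math. \textbf{246} (2004).

\bibitem[LS]{LS} H.-Y. Lin and E.~Shinder, \emph{Motivic invariants of birational maps}, Ann. of Math. \textbf{199} (2024).

\bibitem[Puk]{Puk} A.~Pukhlikov, \emph{Birationally rigid varieties}, Amer. Math. Soc., 2013.

\bibitem[Put]{Put} P.~J. Puts, \emph{On some Fano-threefolds that are sections of Grassmannians}, Indag. Math. \textbf{44} (1982).

\bibitem[Zik]{Zik} S.~Zikas, \emph{Rigid birational involutions of $\p^3$ and cubic threefolds}, J. \'Ec. polytech. Math. \textbf{10} (2023).

\end{thebibliography}

\end{document}
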